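\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Runge theorem for compact minimal surfaces]{A Runge theorem \\ for compact minimal surfaces \\ in the 3-sphere}
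\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every conformal minimal immersion of an open Riemann surface into the round 3-sphere is, on each compact subset, a smooth limit of pieces of compact immersed minimal surfaces of genus at least two. No condition on the topology, the umbilical points, the flux or the Morse index is needed. In particular, every real simply periodic solution of the sinh-Gordon equation whose minimal surface closes up is a limit, together with its spectral data, of solutions that belong to compact surfaces. The given surface is first extended to a compact surface which is not minimal. The extension is then perforated along many thin geodesic quadrilaterals, a saddle point of the area with this boundary is found, and the result is continued by reflection.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

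\section{Introduction}

The purpose of this paper is to determine which minimal surfaces in the unit sphere $S^3$ occur, up to an arbitrarily small error, as pieces of \emph{compact} minimal surfaces. All surfaces are immersed, without branch points. A \emph{compact surface} has no boundary, whereas a \emph{compact domain} has a smooth boundary and need not be connected.

We begin with the background of the question. In a holomorphic coordinate $z$, a conformal minimal immersion into $S^3$ has a metric $\tfrac14e^u|dz|^2$ and a holomorphic Hopf differential $Q\,dz^2$, which are related by the Gauss equation
\begin{equation}\label{eq:gauss}
\Delta u+\tfrac12e^u-32\,|Q|^2e^{-u}=0 .
\end{equation}
Away from the umbilical points, which are the zeros of $Q$, one can make $Q$ constant of modulus $\tfrac18$, and \eqref{eq:gauss} becomes the sinh-Gordon equation $\Delta u+\sinh(u)=0$. Local minimal surfaces thus depend on arbitrary analytic functions.

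Compact minimal surfaces are much more rigid. \textsc{Almgren} \cite{Alm} showed that those of genus $0$ are great spheres. Tori have no umbilical points, and by the work of \textsc{Pinkall} and \textsc{Sterling} \cite{PS}, \textsc{Hitchin} \cite{Hi} and \textsc{Bobenko} \cite{Bo} they are of finite type, which means that they are described by algebraic spectral curves. \textsc{Carberry} and \textsc{Schmidt} \cite{CS} proved that the spectral curves of constant mean curvature tori in $S^3$ are dense among those of finite type. \textsc{Klein} \cite{Kl} extended the spectral theory to all simply periodic solutions of the sinh-Gordon equation, and showed that finite type data are dense among the periodic Cauchy data he calls tame.

In the final section of \cite{Kl}, Klein proposes to apply this theory to compact minimal surfaces of genus $g\geq2$, by studying periodic solutions near the singularities that are caused by umbilical points. A basic question for such a programme is which solutions, which local configurations of umbilical points, and which spectral data actually arise from compact surfaces. Many surfaces of higher genus are known. They have been found by reflection (\textsc{Lawson} \cite{La}; see also \cite{KPS,ChS,BHS}), by gluing (for example \textsc{Kapouleas} and \textsc{Yang} \cite{KY}) and by eigenvalue optimization (\textsc{Karpukhin}, \textsc{Kusner}, \textsc{McGrath} and \textsc{Stern} \cite{KKMS}). Lawson's examples have been analysed with integrable systems by \textsc{L.~Heller}, \textsc{S.~Heller} and \textsc{Traizet} \cite{He,HHT}. None of these methods allows one to prescribe a piece of the surface.

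Our result is that compactness imposes no closed condition at all on the pieces of a minimal surface.

\begin{thm}\label{T:main}
Let $X$ be a Riemann surface without compact components, $f:X\to S^3$ a conformal minimal immersion, and $M\subset X$ a compact domain. Then there exist compact, connected Riemann surfaces $X_n$ of genus $\geq2$, conformal minimal immersions $f_n:X_n\to S^3$ and holomorphic embeddings $\iota_n:M\to X_n$ such that
$$ f_n\circ\iota_n\longrightarrow f|M\qquad\text{in } C^\infty(M). $$
\end{thm}

The domain $M$ may have any topology and any Morse index, it may contain umbilical points of any order, and its cycles may carry flux. By exhaustion, every complete orientable minimal surface in $S^3$ is a pointed smooth limit of compact ones. To our knowledge, the theorem is new even for a small disc around an isolated umbilical point.

The statement is modelled on Runge's theorem. For minimal surfaces in $\R^n$, where no compact examples exist, an extensive Runge theory has been built on the Weierstrass representation; see the book \cite{AFL} of \textsc{Alarc\'on}, \textsc{Forstneri\v c} and \textsc{L\'opez}. Theorem~\ref{T:main} can also be read as a density theorem for compact leaves in \textsc{Gromov}'s space of complete minimal surfaces \cite{Gr}. For surfaces of constant extrinsic curvature in hyperbolic 3-manifolds, a theorem of that kind is due to \textsc{Labourie} \cite{Lab}.

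We now describe the idea of the proof, which is variational and does not use integrability. Write the points of $S^3$ as $(\cos t\,e^{ia},\sin t\,e^{ib})$. Over the corners of a rectangle in the $(a,b)$-plane with sides $\alpha=\pi/k$ and $\beta=\pi/l$ there lie four geodesic arcs $0\leq t\leq\frac\pi2$. They form the quadrilateral from which Lawson constructed his surfaces. Consider instead a surface that crosses these arcs at the height $t$. We cut the rectangle out of it and join the four sides of the hole to the quadrilateral by thin triangles, which point alternately up and down, as in the graphs of \textsc{Jenkins} and \textsc{Serrin} \cite{JS}. The triangles have the total area
$$ 2\alpha\,(1-\sin t)+2\beta\,(1-\cos t), $$
which is a strictly convex function of $t$ with its minimum at $\tan t=\alpha/\beta$. The quadrilateral therefore acts on the surface like a spring, whose rest position and strength we can choose. A fine lattice of such springs exerts a prescribed force density, so it can balance the mean curvature of any surface that is transverse to the $t$-direction. This resembles the ``strange term'' of \textsc{Cioranescu} and \textsc{Murat} \cite{CM} in perforated domains. The half-turns about all the arcs generate a finite group, and so reflection yields a compact surface without any period problem.

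Two difficulties have to be overcome. First, the springs cannot be used where the surface is tangent to the $t$-direction, so the surface has to be minimal there from the outset. Second, $M$ may be unstable, so we cannot simply minimize area.

The paper is organized as follows. Section~\ref{Se:folds} contains three lemmas on strips and folds. They are used in Section~\ref{Se:extension} to extend $M$ to a compact surface that is minimal wherever it is tangent to the $t$-direction. In Section~\ref{Se:limit} we introduce the functional that describes a continuum of springs, and we show that the extended surface is a strict saddle point for it. Section~\ref{Se:perforation} relates this functional to the area of perforated surfaces. In Section~\ref{Se:existence} we find saddle points of the latter, in Section~\ref{Se:regularity} we prove their regularity, and in Section~\ref{Se:reflection} we complete the proof of Theorem~\ref{T:main}. Section~\ref{Se:consequences} draws the consequences for the sinh-Gordon equation and its spectral data, and Section~\ref{Se:perspectives} lists questions that remain open. An elementary calculation is deferred to Appendix~\ref{Ap:barrier}.

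\part{Extension to a compact surface}

\section{Strips and folds}
\label{Se:folds}

We write the points of $S^3\subset\C^2$ as $(\cos t\,e^{ia},\sin t\,e^{ib})$ with $(a,b)\in T^2:=(\R/2\pi\Z)^2$ and $0\leq t\leq\frac\pi2$. We call the great circles $t=0$ and $t=\frac\pi2$ the \emph{axes}. On their complement the metric is
\begin{equation}\label{eq:metric}
dt^2+\cos^2t\,da^2+\sin^2t\,db^2 ,
\end{equation}
and we have the projection $p=(a,b)$ onto $T^2$, whose fibres are geodesic arcs. The words \emph{flat}, \emph{left} and \emph{right} refer to the metric $da^2+db^2$ and the standard orientation of $T^2$. The half-turn about the fibre over $(a,b)$ is the isometry
\begin{equation}\label{eq:halfturn}
R_{a,b}(w_1,w_2)=(e^{2ia}\,\overline{w}_1,\;e^{2ib}\,\overline{w}_2).
\end{equation}
The preimage under $p$ of a straight line is invariant under the half-turns about all its fibres, and is therefore minimal \cite{La}. The surfaces $a=\mathrm{const}$ and $b=\mathrm{const}$ are totally geodesic.

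For an immersion $f$ of a surface into $S^3$ we denote by $\nu$, $\II$ and $H$ a unit normal, the second fundamental form and the mean curvature.

\begin{Def}
The \emph{critical set} $Z(f)$ is the closed set of those points which are mapped to an axis, or at which the Jacobian of $p\circ f$ vanishes. A point of the second kind is a \emph{simple fold} if the differential of this Jacobian is non-zero there.
\end{Def}

Off the axes, the Jacobian of $p\circ f$ is a nowhere vanishing multiple of $\langle\nu,\partial_t\rangle$.

\begin{lem}\label{L:fold}
Let $c$ be a curve in an immersed surface. Suppose that $c$ misses the axes, that $\partial_t$ is tangent to the surface along $c$, that $H=0$ along $c$, and that the projection $\bar c$ of $c$ to $T^2$ is regular. Let $\kappa$ be the flat curvature of $\bar c$, counted positive for left turns. Then $\kappa$ and $\II(\partial_t,\partial_t)$ have the same zeros.

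If $\kappa$ has no zeros, then the critical set coincides with $c$ near $c$ and consists of simple folds. In this case the two sides of $c$ are graphs over the left side of $\bar c$ if $\kappa<0$, and over its right side if $\kappa>0$.
\end{lem}

\begin{proof}
At a given point choose positively oriented Euclidean coordinates $(x,y)$ of the $(a,b)$-plane in which $\bar c$ is $y=\frac12\kappa x^2+o(x^2)$, and let $t=t_c(x)$ along $c$. The surface is a graph $y=y(x,t)$, and up to terms of third order
$$ y(x,t)=\tfrac12\kappa x^2+\tfrac12k\,(t-t_c(x))^2,\qquad k:=y_{tt}. $$
At the given point this graph touches the minimal surface $y=0$, which contains the fibre. Hence $\II(\partial_t,\partial_t)$ is a non-zero multiple of $k$, and $H$ is a non-zero multiple of the trace $|\partial_x|^{-2}(\kappa+k\,t_c'^2)+k$ of the Hessian. So $k$ is a negative multiple of $\kappa$. Since the Jacobian of the projection is $y_t$, all claims follow.
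\end{proof}

The next lemma solves Bj\"orling's problem formally.

\begin{lem}\label{L:formal}
Let $c$ be a compact arc or a closed curve that is the core of an immersed orientable strip. The strip can be changed, without changing $c$ and the tangent planes along $c$, so that $H$ vanishes to infinite order along $c$. No change is needed over those parts of $c$ near which the strip is already minimal.
\end{lem}

\begin{proof}
Use coordinates $(x,y)$ on the strip with $c=\{y=0\}$. The equation $H=0$ for the normal graph of a function $v$ is elliptic, and so it can be solved for $v_{yy}$. It therefore has a unique formal solution $\sum_{k\geq2}v_k(x)\,y^k$ with smooth coefficients. The $v_k$ vanish where the strip is already minimal. Borel's construction realizes the series by a smooth function $\sum v_k(x)\,y^k\zeta(y/\eps_k)$, where $\zeta$ is a cut-off function and $\eps_k\to0$ rapidly.
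\end{proof}

Let $D$ be a compact domain in an immersed oriented surface, each of whose components has a boundary. We call $D$ \emph{non-degenerate} if $\Delta+|\II|^2+2$ has trivial Dirichlet kernel on $D$. The Dirichlet eigenvalues decrease strictly and continuously when a growing collar is added to $D$. Every such domain therefore has arbitrarily small non-degenerate enlargements.

\begin{Def}\label{D:prepared}
Let $f$ be an immersion and $K$ a compact subset of its domain. The pair $(f,K)$ is \emph{prepared} if $H$ vanishes to infinite order on $K$, if $Z(f)\subset K$, and if every point of $Z(f)$ is an interior point of $K$ or a simple fold.
\end{Def}

\begin{lem}\label{L:correct}
Let $f:N\to S^3$ be an immersion of an oriented surface, and let $K\subset N$ be a compact set that contains no component of $N$. Suppose that $H$ vanishes to infinite order on $K$.
\begin{enumerate}
\item For small $w>0$ there are immersions $f_w:N\to S^3$ that are minimal on the open $w$-neighbourhood $K_w$ of $K$, with $\|f_w-f\|_{C^k}=O(w^k)$ for every $k$.
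\item If $N$ is compact and $(f,K)$ is prepared, then $Z(f_w)\subset K_w$ for small $w$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{For (1).} Choose a non-degenerate domain $D$ whose interior contains $K$. Let $\zeta_w$ equal $1$ on $K_w$ and vanish outside $K_{3w}$, with $j$-th derivatives of size $O(w^{-j})$. By Taylor's theorem, every $C^k$-norm of $\zeta_wH$ decays faster than any power of $w$. The inverse function theorem gives a function $v_w$ on $D$, zero on $\partial D$, whose normal graph has the mean curvature $(1-\zeta_w)H$. By the Schauder estimates, every $C^k$-norm of $v_w$ also decays faster than any power of $w$. We multiply $v_w$ by a fixed cut-off function that equals $1$ near $K$, and take the normal graph of the product.

\emph{For (2).} By compactness, $Z(f_w)$ lies in any given neighbourhood of $Z(f)$ when $w$ is small. Near an interior point of $K$ there is nothing more to show. Near a simple fold, the points of $Z(f_w)$ have distance $O(\|f_w-f\|_{C^1})=o(w)$ from $Z(f)\subset K$.
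\end{proof}

\section{A compact extension that is minimal near its critical set}
\label{Se:extension}

We first reduce to the connected case.

\begin{lem}\label{L:connect}
Let $f$, $X$ and $M$ be as in Theorem~\ref{T:main}. Then $f|M$ is a $C^\infty$-limit of restrictions of minimal immersions $f':X'\to S^3$ with the following properties: $X'$ is connected, oriented and non-compact, $f'$ is not totally geodesic, and $X'$ contains a connected compact domain $M'\supset M$ of genus $\geq2$.
\end{lem}

\begin{proof}
Add to $X$ a punctured copy of Lawson's surface of genus $2$ \cite{La}, and add to $M$ a compact domain of genus $2$ in this copy. Join the components of $M$ by bands, compatibly with the orientations. Extend $f$ from a neighbourhood of $M$ to an immersion of narrow bands, by choosing immersed arcs and normal fields along them. By Lemma~\ref{L:formal} we may assume that $H$ vanishes to infinite order on the union $K$ of $M$ and the cores of the bands. Now apply Lemma~\ref{L:correct}(1) and put $X':=K_w$.
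\end{proof}

\begin{prop}\label{P:extension}
Let $f:X\to S^3$ be a minimal immersion of a connected, oriented, non-compact surface that is not totally geodesic, and let $M\subset X$ be a connected compact domain. Then $f|M$ is a $C^\infty$-limit of restrictions of immersions $\wh f:S\to S^3$, where $S\supset M$ is a compact, connected, oriented surface and $\wh f$ is minimal on a neighbourhood of $M\cup Z(\wh f)$.
\end{prop}

\begin{proof}
\emph{Step 1: General position.} The umbilical points are isolated, so after enlarging $M$ there are none on $\partial M$. Let $e_1,e_2$ be local unit vector fields in the asymptotic directions along $\partial M$. The group $\mathrm{SO}(4)$ acts simply transitively on the oriented orthonormal frames $(e_1,e_2,\nu)$ of $S^3$. Among these frames, the conditions that the base point lies on an axis, or that $\partial_t=\pm e_i$, have codimension $2$, and $\langle\nu,\partial_t\rangle=0$ is a regular level set.

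By parametric transversality we may therefore assume, after an arbitrarily small rotation, that $f(\partial M)$ misses the axes, that $\langle\nu,\partial_t\rangle$ has only simple zeros $x_1,\dots,x_m$ on $\partial M$, and that $\II(\partial_t,\partial_t)\neq0$ at these zeros. At $x_i$ the derivative of $\langle\nu,\partial_t\rangle$ in the direction $\partial_t$ is $-\II(\partial_t,\partial_t)$. Near $x_i$ the set $Z(f)$ is thus an arc that is transverse to $\partial M$ and to $\partial_t$. Its projection is regular, and has $\kappa\neq0$ by Lemma~\ref{L:fold}.

\emph{Step 2: Closing the folds.} Let $f^*:X^*\to S^3$ be the image of $f$ under the reflection $(a,b,t)\mapsto(-a,b,t)$, defined on a second copy of $X$. The critical arc that leaves $M$ at $x_i$ and the one that enters $M^*$ at $x_i^*$ have projections whose curvatures are of the same sign. We can join these projections by a curve whose curvature keeps that sign. Indeed, such a curve is given by its radius of curvature $r(\theta)>0$ as a function of the tangent angle, and it has the displacement $\int r(\theta)\,e^{i\theta}\,|d\theta|$. If $\theta$ runs through enough full turns, then every displacement can be obtained, with $r$ prescribed near the two ends.

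Lift this curve to an arc $c_i$ that continues the two critical arcs and misses the axes. Choose a strip along $c_i$ which is tangent to $\partial_t$ along $c_i$ and agrees with $f$ and $f^*$ near the ends, and apply Lemma~\ref{L:formal} to it. Attaching these strips to thin neighbourhoods of $M$ and $M^*$ gives an immersed surface, which we again denote by $f:N\to S^3$. Put $K:=M\cup M^*\cup\bigcup_ic_i$. By Lemma~\ref{L:fold}, the pair $(f,K)$ is prepared once $N$ has been shrunk to a small neighbourhood of $K$.

\emph{Step 3: A concave boundary.} On $N\setminus K$ the map $p\circ f$ is a local diffeomorphism, and we use it to pull back the flat structure of $T^2$. Choose a compact neighbourhood $N_1$ of $K$ that is bounded by flat polygons without straight angles. Orient the boundary so that $N_1$ lies to the left, and bend each side slightly so that it turns to the right. A corner with interior angle $>\pi$ can be rounded off by an arc that turns to the right.

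A corner with interior angle $<\pi$ is removed as follows. In Euclidean coordinates centred at the corner, $N_1$ is locally $\{x\leq0,\ g_-(x)\leq y\leq g_+(x)\}$ with $g_+''>0>g_-''$. Fix $0<\eps\ll r\ll1$. Increase $g_+$ on $[-\eps,0]$ and extend it to $[0,r]$, so that $g_+>0$ and $g_+''>0$ everywhere and $g_+$ is almost constant on $[0,r]$. Do the same with $-g_-$. This draws the corner out into a thin band, which we cut off at the boundary of the flat disc $\Delta\subset T^2$ of radius $r$ around the corner. To the end of the band we glue a new copy of $T^2\setminus\Delta$. The remainder of $\partial\Delta$ turns to the right, and the two new corners have interior angles $>\pi$, so they can be rounded off.

We obtain a compact surface with boundary $N_2\supset K$ and a flat local isometry $N_2\setminus K\to T^2$ that agrees with $p\circ f$ near $K$. The boundary of $N_2$ is smooth and has $\kappa<0$. Extend $t\circ f$ from a neighbourhood of $K$ to a smooth function $t:N_2\setminus K\to(0,\frac\pi2)$. This extends $f$ to $N_2$ without new critical points.

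\emph{Step 4: Doubling.} Let $\bar c$ be a boundary curve of $N_2$ and $c$ its lift to $t=\frac\pi4$. Lemma~\ref{L:formal}, applied to the ruled surface over $\bar c$, gives an immersed annulus on which $H$ vanishes to infinite order along $c$. By Lemma~\ref{L:fold}, its two halves are graphs over a collar of $\bar c$ in $N_2$, and $c$ consists of simple folds. Take two copies of $N_2$. Change the function $t$ near $\bar c$ so that it describes the upper half on the first copy and the lower half on the second. When this is done for every $\bar c$, the two copies fit together to an immersed compact surface $S$. It is prepared with respect to the union of the two copies of $K$ and the curves $c$.

Finally replace $S$ by the component of its orientation cover that contains the lift of the oriented surface $M$, and apply Lemma~\ref{L:correct}.
\end{proof}

\part{Perforated minimal surfaces}

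\section{The limit functional}
\label{Se:limit}

This part of the paper is devoted to the following theorem.

\begin{thm}\label{T:perforate}
Let $S$ be a compact, connected, oriented surface, $M\subset S$ a connected compact domain, and $f:S\to S^3$ an immersion that is minimal on a neighbourhood of $M\cup Z(f)$. Then there exist minimal immersions $f_n:X_n\to S^3$ of compact, connected, oriented surfaces and embeddings $\iota_n:M\to X_n$ with $f_n\circ\iota_n\to f|M$ in $C^\infty$.
\end{thm}

We will work with sets $E$ of finite perimeter in a Riemannian 3-manifold; see \cite{Ma,Si} for their general theory. We write $\chi_E$ for the characteristic function, $|E|$ for the volume and $\mu_E$ for the perimeter measure. Convergence of sets means $L^1$-convergence of $\chi_E$. The following known results will be used.
\begin{itemize}
\item[(G1)] If $E_k\to E$ and $\mu_{E_k}\to\mu_E$ weakly on an open set, then the reduced boundaries converge there as varifolds (\textsc{Reshetnyak}'s theorem, see \cite{Ma}).
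\item[(G2)] Suppose that integral varifolds with uniformly bounded mean curvature converge to a smooth surface of multiplicity one. Then on compact sets they are eventually graphs which converge in $C^1$, and in $C^\infty$ if the varifolds are stationary. Near a point of density one, a stationary integral varifold is a smooth disc of multiplicity one (\textsc{Allard} \cite{All}).
\item[(G3)] The boundary of a set that locally minimizes perimeter is a smooth embedded minimal surface (see \cite{Si}).
\item[(G4)] Let $T$ be an area-minimizing integral 2-current whose boundary is a smooth curve of multiplicity one. Near a point of this curve, $\spt T$ is an embedded $C^1$ surface. Either the curve is its boundary, or the curve lies in its interior and the multiplicities on the two sides differ by one (\textsc{Hardt} and \textsc{Simon} \cite{HS}; for Riemannian manifolds \textsc{Steinbr\"uchel} \cite{St}).
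\end{itemize}

If $f$ is minimal everywhere, Theorem~\ref{T:perforate} is trivial. Otherwise we fix a non-degenerate compact domain $D\neq S$ such that $f$ is minimal near $D$ and the interior $D^\circ$ contains $M\cup Z(f)$. Let $U$ be an open neighbourhood of $S\setminus D^\circ$ whose closure misses $Z(f)$. The renaming
\begin{equation}\label{eq:swap}
(a,b,t)\longmapsto(b,a,\tfrac\pi2-t)
\end{equation}
preserves the form of \eqref{eq:metric}. We apply it over some components of $S\setminus Z(f)$, so that $\langle\nu,\partial_t\rangle>0$ holds everywhere on $\overline U$. On $U$ we use $(a,b)=p\circ f$ as local coordinates and put $t_0:=t\circ f$.

Choose a unit vector field $\mathbf n$ along $f$ with $\langle\mathbf n,\nu\rangle>0$ on $S$ and $\mathbf n=\partial_t$ on $U$. For small $\delta>0$ we have $2\delta<t_0<\frac\pi2-2\delta$ on $U$, and
$$ \Phi(x,\tau):=\cos\tau\,f(x)+\sin\tau\,\mathbf n(x) $$
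is a local diffeomorphism into $S^3$ on the open set
$$ Y:=\bigl(S\times(-2\delta,2\delta)\bigr)\cup\wh U\subset S\times\R. $$
Here and below, $\wh B:=\{(x,\tau)\mid x\in B,\ 0<t_0(x)+\tau<\frac\pi2\}$ is the \emph{prism} over a set $B\subset U$. We give $Y$ the metric pulled back by $\Phi$. It has finite volume, and on $\wh U$ the metric is \eqref{eq:metric} with $t=t_0+\tau$. We call $\{|\tau|\leq\delta\}$ the \emph{slab} and put $E_0:=\{\tau<0\}$. Let $\calC$ be the class of sets of finite perimeter in $Y$ which agree with $E_0$ outside the slab.

The area of the graph $\tau=v(x)$ of a $C^1$-small function has an expansion
\begin{equation}\label{eq:taylor}
A(v)=A(0)+\int_Uh\,v\,da\,db+\tfrac12\calQ(v)+O\bigl(\|v\|_{C^1}\|v\|_{H^1}^2\bigr).
\end{equation}
The function $h$ is a multiple of $H$, so it is smooth and has compact support in $S\setminus D$. The quadratic form $\calQ(v)=\int_Sv\,Lv$ belongs to a self-adjoint elliptic operator $L$ and satisfies G{\aa}rding's inequality. For $v\in H^1_0(D)$ it is the index form of the normal variation $\langle\mathbf n,\nu\rangle v$. Hence $\calQ$ is non-degenerate on $H_0^1(D)$.

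We fix a subspace $V\subset C_c^\infty(D^\circ)$ on which $\calQ$ is negative definite and whose dimension is the index of $\calQ$ on $H_0^1(D)$. Then $\calQ$ is positive definite on the $\calQ$-orthogonal complement of $V$ in $H_0^1(D)$. For $E\in\calC$ we define the \emph{moment} $m(E)\in V^*$ by
$$ m(E)(\xi):=\int_SL\xi(x)\int_{-\delta}^{\delta}(\chi_E-\chi_{E_0})(x,\tau)\,d\tau . $$
It is Lipschitz continuous with respect to the $L^1$-distance. For the subgraph of $v$ it equals $m(v):=\calQ(v,\cdot\,)|_V$.

Finally let $\sigma\geq0$ be a smooth function on $S$ whose zero set is $D$. For a large constant $\Lambda$ put
$$ \rho_a:=\Lambda\sigma\sin t_0+h\cos t_0,\qquad\rho_b:=\Lambda\sigma\cos t_0-h\sin t_0 . $$
These functions on $U$ vanish on $U\cap D$ and are positive on $S\setminus D$. The \emph{limit functional} on $\calC$ is
\begin{equation}\label{eq:limit}
\A(E):=\mu_E(Y)+\int_{\wh U}\bigl(\rho_a\cos t\,(1-\chi_E)+\rho_b\sin t\,\chi_E\bigr)\,dt\,da\,db .
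\end{equation}
For the subgraph of $v$, the second term is
$$ \int_U\bigl(\rho_a\,(1-\sin(t_0+v))+\rho_b\,(1-\cos(t_0+v))\bigr)\,da\,db . $$
Since $\rho_a\cos t_0-\rho_b\sin t_0=h$ and $\rho_a\sin t_0+\rho_b\cos t_0=\Lambda\sigma$, the linear term in \eqref{eq:taylor} is cancelled, and
\begin{equation}\label{eq:taylor2}
\A(\{\tau<v\})-\A(E_0)=\tfrac12\calQ(v)+\tfrac12\Lambda\int_U\sigma v^2\,da\,db+O\bigl(\|v\|_{C^1}\|v\|_{H^1}^2\bigr).
\end{equation}

The next proposition is a version of \textsc{White}'s minimax property of non-degenerate critical points \cite{Wh}. Its proof follows the selection principle of \textsc{Cicalese} and \textsc{Leonardi} \cite{CL}, as it is used in \cite{AFM,IM}.

\begin{prop}\label{P:saddle}
If $\Lambda$ is large enough, there exists $\eta_0>0$ such that $\A(E)>\A(E_0)$ holds for every $E\in\calC$ with $m(E)=0$ and $0<|E\sd E_0|\leq\eta_0$.
\end{prop}

\begin{proof}
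We first show that for large $\Lambda$ there is $c>0$ with
\begin{equation}\label{eq:coercive}
\calQ(v)+\Lambda\int_U\sigma v^2\,da\,db+\Lambda\,|m(v)|^2\geq c\,\|v\|_{H^1}^2\qquad\text{for all }v\in H^1(S).
\end{equation}
By G{\aa}rding's inequality it suffices to prove this with the $L^2$-norm on the right. If that failed, there would be $v_k$ of $L^2$-norm $1$ for which the left side with $\Lambda=k$ is at most $1/k$. The $v_k$ are bounded in $H^1$. A weak limit $v$ has $L^2$-norm $1$, vanishes outside $D$, and satisfies $m(v)=0$ and $\calQ(v)\leq0$. This contradicts the choice of $V$. We now fix $\Lambda$.

Extend the outer unit normal of $E_0$ to a compactly supported vector field of length $\leq1$. The divergence theorem for this field gives a constant $\Lambda_0>0$ with
\begin{equation}\label{eq:calib}
\A(E)\geq\A(E_0)-\Lambda_0\,|E\sd E_0|\qquad\text{for all }E\in\calC .
\end{equation}
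Suppose that the proposition is false. Then there are $E_k\in\calC$ with $m(E_k)=0$, $\A(E_k)\leq\A(E_0)$ and $0<\eta_k:=|E_k\sd E_0|\to0$. Let $F_k$ minimize
$$ J_k(F):=\A(F)+|m(F)|+2\Lambda_0\,\bigl||F\sd E_0|-\eta_k\bigr| $$
in $\calC$. We have $J_k(F_k)\leq J_k(E_k)\leq\A(E_0)$. With \eqref{eq:calib} this gives $\frac23\eta_k\leq|F_k\sd E_0|\leq2\eta_k$. It follows that $F_k\to E_0$ and $\mu_{F_k}(Y)\to\mu_{E_0}(Y)$. Moreover there is $C$, independent of $k$, with
\begin{equation}\label{eq:almostmin}
\mu_{F_k}(Y)\leq\mu_F(Y)+C\,|F\sd F_k|\qquad\text{for all }F\in\calC .
\end{equation}

Assume that $\spt\mu_{F_k}$ contains a point $q$ with $\tau=-\delta$. Then $g(R):=|B_R(q)\setminus F_k|$ is positive for $R>0$. For almost all $R$ below a fixed small $R_0$, comparison with $F_k\cup B_R(q)$ and the isoperimetric inequality give $c_0\,g^{2/3}\leq2g'+Cg$. So $g(R_0)$ has a positive lower bound, which is impossible for large $k$. Points with $\tau=\delta$ are excluded in the same way.

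By \eqref{eq:almostmin}, the boundaries of the $F_k$ now have uniformly bounded mean curvature. By (G1) and (G2), $F_k$ is the subgraph of a function $v_k\neq0$ with $v_k\to0$ in $C^1$. For large $k$ we have $|m(v_k)|\geq\frac12\Lambda|m(v_k)|^2$. Then \eqref{eq:taylor2} and \eqref{eq:coercive} give $J_k(F_k)>\A(E_0)$, a contradiction.
\end{proof}

\section{The asymptotic behavior of the area under perforation}
\label{Se:perforation}

Let $n$ be a large integer and $d:=2\pi/n$. Let $x_j$ run through the $O(d^{-2})$ points of $S\setminus D$ whose coordinates $(a_j,b_j)$ lie in $(d\Z)^2$. Put
$$ \alpha_j:=\pi\Big/\Bigl\lceil\frac{2\pi}{d^2\rho_a(x_j)}\Bigr\rceil,\qquad\beta_j:=\pi\Big/\Bigl\lceil\frac{2\pi}{d^2\rho_b(x_j)}\Bigr\rceil . $$
Then, uniformly in $j$,
\begin{equation}\label{eq:sizes}
2\alpha_j=d^2\rho_a(x_j)+O(d^4),\qquad2\beta_j=d^2\rho_b(x_j)+O(d^4).
\end{equation}
Around $x_j$ we consider the following subsets of $U$:
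\begin{align*}
\text{the \emph{hole}}\quad&P_j:=\{|a-a_j|<\alpha_j/2,\ |b-b_j|<\beta_j/2\},\\
\text{the \emph{box}}\quad&W_j:=\{|a-a_j|\leq d^{3/2},\ |b-b_j|\leq d^{3/2}\},\\
\text{the \emph{cell}}\quad&C_j:=\{|a-a_j|<d/2,\ |b-b_j|<d/2\}.
\end{align*}
The cells are disjoint. The prism $\wh P_j$ has two \emph{$a$-faces}, which lie over the sides of length $\alpha_j$ and have the area element $\cos t\,dt\,da$. It has two \emph{$b$-faces} with the area element $\sin t\,dt\,db$, and four \emph{edges}. The diagonals divide $P_j$ into four triangles.

\begin{Def}
Let $\calC_n$ be the class of sets $E\subset Y$ of finite perimeter with the following two properties.
\begin{enumerate}
\item In each $\wh P_j$, the set $E$ consists of the prisms over the two triangles adjacent to the $a$-faces.
\item Outside the slab and the prisms $\wh W_j$, the set $E$ agrees with $E_0$.
\end{enumerate}
For $E\in\calC_n$ we call the restriction of $\mu_E$ to $Y\setminus\bigcup_j\wh P_j$ the \emph{area measure} of $E$, and we denote its total mass by $\A_n(E)$.
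\end{Def}

Thus $\A_n(E)$ counts the boundary of $E$ outside the closed hole prisms, together with those parts of the $b$-faces which $E$ touches from outside and those parts of the $a$-faces which it does not touch. The oriented surface formed by these pieces has exactly the edges as its boundary.

The difference $\mu_E(Y)-\A_n(E)$ is the area of the walls over the diagonals. It does not depend on $E$, and it is bounded in $n$. In particular $\A_n$ is lower semicontinuous and has compact sublevel sets. We denote by $E_{0,n}\in\calC_n$ the set that agrees with $E_0$ outside the $\wh P_j$.

\begin{prop}\label{P:gamma}
\begin{enumerate}
\item We have $\A_n(E_{0,n})\to\A(E_0)$.
\item If $E_n\in\calC_n$ and $\A_n(E_n)$ is bounded, then a subsequence converges to some $E\in\calC$. Along any such subsequence, $\A(E)\leq\liminf\A_n(E_n)$.
\item If in (2) also $\limsup\A_n(E_n)\leq\A(E)$, then $\mu_{E_n}\to\mu_E$ weakly on $D^\circ\times(-\delta,\delta)$.
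\end{enumerate}
\end{prop}

\begin{proof}
\emph{For (1).} The holes remove the area $O(d^2)$ from $\{\tau=0\}$. By \eqref{eq:sizes}, the contributions of the faces form a Riemann sum for the integral in \eqref{eq:limit}.

\emph{For (2) and (3).} The perimeters are bounded and the total volume of the $\wh W_j$ tends to zero, which gives the convergent subsequence. Let $W_j'$ be the open square around $x_j$ of twice the size of $W_j$. We split the area measure of $E_n$ into the part $\mu_n''$ on $\bigcup_j\wh W_j'$ and the remainder $\mu_n'$. Both (2) and (3) follow from two claims:
\begin{itemize}
\item[(i)] Every weak limit $\mu'$ of a subsequence of $\mu_n'$ satisfies $\mu'\geq\mu_E$.
\item[(ii)] The lower limit of $\mu_n''(Y)$ is at least the integral in \eqref{eq:limit}.
\end{itemize}

Over $D^\circ$, claim (i) is the lower semicontinuity of perimeter. In a coordinate neighbourhood in $\wh U$, consider the vector field $e=k\,\partial_a+l\,\partial_b+s\,\partial_t$ with integers $k,l,s$ and $(k,l)\neq(0,0)$. The function $la-kb$ is constant along $e$, and on the $\wh W_j'$ its distance from $d\Z$ is $O(d^{3/2})$. So there are smooth functions $\omega_n$ of $la-kb$, with values in $[0,1]$, which vanish on the $\wh W'_j$ and tend to $1$ in $L^1$. As distributions,
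$$ \omega_n\,\partial_e\chi_{E_n}=\partial_e(\omega_n\chi_{E_n})\longrightarrow\partial_e\chi_E . $$
Multiplication by the volume density shows $|\langle\nu_E,e\rangle|\,\mu_E\leq|e|\,\mu'$, where $\nu_E$ is the measure-theoretic normal. The countably many directions $e/|e|$ are dense, and (i) follows.

For (ii) fix $\eps>0$ and consider $t\in[\eps,\frac\pi2-\eps]$. For almost every $t$, the slice of $E_n$ at the height $t$ has finite perimeter. Let $\ell_j(t)$ be its flat perimeter in $C_j\setminus P_j$, and let $\theta_j(t)$ be the mean value of its characteristic function $\chi$ over $C_j$. We call $(j,t)$ \emph{good} if $\ell_j(t)<\frac12d^{3/2}$. By the coarea formula, $\sum_j\int\ell_j\,dt$ is bounded, and so
\begin{equation}\label{eq:bad}
\sum_jd^2\,\bigl|\{t\mid(j,t)\text{ is not good}\}\bigr|=O(d^{1/2}).
\end{equation}

Let $(j,t)$ be good. Except for a set of values of $a$ of measure $<d^{3/2}$, the segment $a=\mathrm{const}$ across $C_j$ misses $\overline{P_j}$, and $\chi$ is constant almost everywhere on it. The same holds for the segments $b=\mathrm{const}$. By Fubini's theorem, almost all these constants have one value $\gamma\in\{0,1\}$. In particular $|\theta_j(t)-\gamma|\leq d^{1/2}$.

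Suppose that $\gamma=0$. For almost every $a$ with $|a-a_j|<\alpha_j/2$, the function $\chi(a,\cdot\,)$ equals $1$ just inside each of the two $a$-faces, and it vanishes on a set of positive measure between this face and $\partial W_j'$. It therefore jumps at least twice in $W_j'\setminus P_j$. So the perimeter of the slice in $W_j'\setminus P_j$, measured in the metric \eqref{eq:metric}, is at least $2\alpha_j\cos t$. If $\gamma=1$, the same argument with $a$ and $b$ exchanged gives the bound $2\beta_j\sin t$. By the coarea formula and \eqref{eq:bad},
$$ \mu_n''(Y)\geq\sum_j\int_\eps^{\pi/2-\eps}\bigl(2\alpha_j\cos t\,(1-\theta_j(t))+2\beta_j\sin t\,\theta_j(t)\bigr)\,dt-O(d^{1/2}). $$
We use \eqref{eq:sizes} and let first $n\to\infty$ and then $\eps\to0$. This proves (ii).
\end{proof}

\section{Existence of saddle points}
\label{Se:existence}

To deal with the instability of $D$, we maximize over the finitely many unstable directions and then minimize over everything else. As in the local min-max theorem of \textsc{Marques} and \textsc{Neves} \cite{MN}, the unstable directions are represented by ambient diffeomorphisms.

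Fix $\zeta\in C_c^\infty((-\frac\delta2,\frac\delta2))$ with $\zeta=1$ near $0$. For $\xi\in V$ let $\Psi_\xi$ be the time-one flow of the vector field $\xi(x)\,\zeta(\tau)\,\partial_\tau$. Then $\Psi_{\xi+\xi'}=\Psi_\xi\circ\Psi_{\xi'}$, and all $\Psi_\xi$ are the identity outside a compact set
$$ K_V\subset D^\circ\times(-\tfrac\delta2,\tfrac\delta2). $$
For large $n$, this set misses the $\wh W_j$.

\begin{prop}\label{P:existence}
There exist $\eta>0$ and, for $n$ in a subsequence, sets $E_n\in\calC_n$ with $E_n\to E_0$ such that the following holds. Here $\Sigma_n$ denotes the support of the area measure of $E_n$.
\begin{enumerate}
\item On every relatively compact open subset of $D^\circ\times(-\delta,\delta)$, the set $\Sigma_n$ is for large $n$ a smooth minimal graph. These graphs converge smoothly to $\{\tau=0\}$.
\item If $F\in\calC_n$ agrees with $E_n$ near $K_V$ and $|F\sd E_n|\leq\eta/2$, then $\A_n(E_n)\leq\A_n(F)$.
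\end{enumerate}
\end{prop}

\begin{proof}
For a set $E$ of finite perimeter, let $I_E(\xi)$ be the change of its perimeter under $\Psi_\xi$. This depends only on the part of $E$ near $K_V$. We have $\A_n(\Psi_\xi E)=\A_n(E)+I_E(\xi)$ on $\calC_n$, and likewise for $\A$ on $\calC$. By the area formula, $I_E$ is a smooth function on $V$. Varifold convergence near $K_V$ implies convergence of these functions in $C^2_{\mathrm{loc}}$.

For small $\xi$, the set $\Psi_\xi E_0$ is the subgraph of $\xi$. So we can choose $r>0$ such that on the ball $|\xi|\leq3r$ the following three statements hold: $I_{E_0}$ has negative definite Hessian and attains its maximum at $0$; the map $\xi\mapsto m(\Psi_\xi E_0)=\calQ(\xi,\cdot\,)$ is the restriction of a linear isomorphism $V\to V^*$; and $|\Psi_\xi E_0\sd E_0|\leq\eta_0/2$. By the homotopy invariance of the Brouwer degree, we can then choose $\eta>0$ such that for every $E\in\calC$ with $|E\sd E_0|\leq\eta$ there exists $\xi_*\in V$ with
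\begin{equation}\label{eq:xistar}
|\xi_*|<r,\qquad m(\Psi_{\xi_*}E)=0,\qquad|\Psi_{\xi_*}E\sd E_0|\leq\eta_0 .
\end{equation}

The functional
$$ \G_n(E):=\max_{|\xi|\leq r}\A_n(\Psi_\xi E)\;\geq\;\A_n(E) $$
is lower semicontinuous. Hence it has a minimizer $E_n'$ among the sets $E\in\calC_n$ with $|E\sd E_0|\leq\eta$. We have
\begin{equation}\label{eq:upper}
\G_n(E_n')\leq\G_n(E_{0,n})=\A_n(E_{0,n})\longrightarrow\A(E_0).
\end{equation}
We pass to a subsequence along which $E_n'$ converges to some $E\in\calC$, and choose $\xi_*$ as in \eqref{eq:xistar}. Put $F_n:=\Psi_{\xi_*}E_n'$. Then $\A_n(F_n)\leq\G_n(E_n')$, and Proposition~\ref{P:gamma}(2) gives $\A(\Psi_{\xi_*}E)\leq\A(E_0)$. By Proposition~\ref{P:saddle} we have $\Psi_{\xi_*}E=E_0$, that is, $F_n\to E_0$.

By Proposition~\ref{P:gamma}(3) and (G1), $I_{F_n}\to I_{E_0}$ in $C^2$ on $|\xi|\leq3r$. For large $n$, the function $I_{F_n}$ is therefore uniformly concave on this ball, and it attains its maximum at a point $\xi_n\to0$. We put
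$$ E_n:=\Psi_{\xi_n}F_n=\Psi_{\xi_*+\xi_n}E_n' . $$
Then $E_n\to E_0$, and $I_{E_n}(\xi)\leq-c\,|\xi|^2$ for $|\xi|\leq r$ with some $c>0$. Since $|\xi_*+\xi_n|\leq r$ for large $n$,
$$ \G_n(E_n)=\A_n(E_n)\leq\G_n(E_n'). $$
So $E_n$ is also a minimizer of $\G_n$, and we may assume $|E_n\sd E_0|<\eta/2$.

\emph{For (2).} We have $I_F=I_{E_n}$, and so $\A_n(F)=\G_n(F)\geq\G_n(E_n)=\A_n(E_n)$.

\emph{For (1).} For large $n$, the given open set misses the $\wh W_j$. Let $\phi_s$ be the flow of a vector field with compact support in it. The function $I_{\phi_sE_n}(\xi)$ is smooth in $(s,\xi)$ and vanishes for $\xi=0$. Hence it is at most $-c\,|\xi|^2+C\,|s|\,|\xi|\leq C's^2$, and
$$ \A_n(E_n)\leq\G_n(\phi_sE_n)\leq\A_n(\phi_sE_n)+C's^2 $$
for small $s$. So the boundary of $E_n$ is stationary in the open set. By \eqref{eq:upper}, Proposition~\ref{P:gamma}(3) and (G1), it converges there to $\{\tau=0\}$ with multiplicity one. Now (G2) applies.
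\end{proof}

\section{Regularity of the saddle points}
\label{Se:regularity}

In this section we show that $\Sigma_n$ is a minimal surface bounded by the edges, and we estimate its area near the axes. We put
$$ G_n:=Y\setminus\Bigl(E_n\cup\bigcup_j\wh P_j\Bigr). $$
All competitors below are admissible in Proposition~\ref{P:existence}(2) for large $n$.

The situation has a symmetry. If we replace $\tau$ by $-\tau$, replace each set by its complement, and apply \eqref{eq:swap}, then $a$-faces and $b$-faces are exchanged and the definitions of $\calC_n$ and $\A_n$ are preserved. It therefore suffices to argue for $\tau<0$.

\begin{lem}\label{L:nocontact}
For large $n$, every point of $\Sigma_n$ with $|\tau|=\delta$ lies in the interior of some $\wh W_j$.
\end{lem}

\begin{proof}
Suppose that $q\in\Sigma_n$ has $\tau=-\delta$ and lies in the interior of no $\wh W_j$. We consider radii $R\leq R_0$, where $R_0$ is small and independent of $n$ and $q$. The volume $g(R):=|G_n\cap B_R(q)|$ is positive for $R>0$. Let $k(R)$ be the area of all faces within $B_R(q)$. It vanishes for $R<c\,d^{3/2}$. For larger $R$,
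\begin{equation}\label{eq:faces}
k(R)\leq C\,(1+R^2/d^2)\,d^2R\leq C'\,(d^{1/2}+R_0)\,R^2 .
\end{equation}

Compare $E_n$ with $E_n\cup(G_n\cap B_R(q))$. For almost every $R$, this shows that the boundary of $G_n$ in $B_R(q)$, outside the closed hole prisms, has area at most $g'(R)+k(R)$. The isoperimetric inequality for $G_n\cap B_R(q)$ then gives
$$ c_0\,g^{2/3}\leq2g'+2k . $$
For very small $R$ we have $k=0$, and hence $g^{1/3}\geq c_0R/6$. As long as $g^{1/3}\geq c_0R/12$, the estimate \eqref{eq:faces} gives $2k\leq\frac14c_0\,g^{2/3}$, provided $R_0$ and $d$ are small, and therefore $(g^{1/3})'\geq c_0/8$. So the inequality $g^{1/3}\geq c_0R/12$ persists up to $R=R_0$. Since $B_{R_0}(q)\subset E_0$ and $E_n\to E_0$, this is impossible for large $n$.
\end{proof}

From now on we fix a large $n$, and we write $E$, $G$ and $\Sigma$ for $E_n$, $G_n$ and $\Sigma_n$. Constants may depend on $n$. The two $b$-faces of $\wh P_j$ lie in the spheres $a=a_j^\pm:=a_j\pm\alpha_j/2$.

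\begin{lem}\label{L:cusp}
There are $s_0>0$ and $C>0$ such that the following holds for every $j$.
\begin{enumerate}
\item The set $\Sigma\cap\wh W_j\cap\{t<s_0\}$ is contained in the union of the two disjoint regions $|a-a_j^\pm|\leq Ct^2$.
\item The part $\Sigma_j^\pm(s)$ of this set with $t<s$ and $|a-a_j^\pm|\leq Ct^2$ has area measure at most $\frac12\beta_js^2+O(s^3)$ as $s\to0$.
\end{enumerate}
The symmetric statements hold near $t=\frac\pi2$, with the $a$-faces in place of the $b$-faces.
\end{lem}

\begin{proof}
\emph{For (1).} Let $(a',a'')$ be one of the three intervals into which $a_j^\pm$ divide $(a_j-\frac d2,a_j+\frac d2)$. On the part of $\wh C_j$ over this interval put
$$ \psi:=\log\tan t-\tfrac12\log\bigl((a-a')(a''-a)\bigr)-5\,(b-b_j)^2,\qquad B:=\{\psi<c\}. $$
If $c$ is sufficiently negative, then $t$ is small on $B$. Then $B$ lies below the slab, so that $G\cap B\subset\wh W_j$. Moreover $\dv(\nabla\psi/|\nabla\psi|)<0$ on $B$ by Lemma~\ref{L:barrier}.

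Suppose that $|G\cap B|>0$. We apply the divergence theorem on $G\cap B\cap\{t>s\}$ and let $s\to0$. The boundary term at $t=s$ is $O(s)$. For almost every $c$ we obtain
$$ \area\bigl(G\cap\{\psi=c\}\bigr)<\mu_G(B). $$
Over $(a',a'')$ there is no $b$-face, so the area measure of $E$ equals $\mu_G$ there. Hence adding $G\cap B$ to $E$ decreases $\A_n$, a contradiction.

So $G\cap B$ is a null set for each of the three intervals. Outside $B$ we have $\tan^2t\geq e^{2c}(a-a')(a''-a)$. Since the end points $a_j\pm\frac d2$ lie outside the box, (1) follows.

\emph{For (2).} Add to $E$ the part of $G\cap\wh W_j$ with $t<s$ and $|a-a_j^\pm|\leq Ct^2$. This replaces $\Sigma_j^\pm(s)$ by the part of the $b$-face with $t<s$, which has the area $\beta_j(1-\cos s)$, and by a subset of $\{t=s,\ |a-a_j^\pm|\leq Cs^2\}$, which has the area $O(s^3)$. This proves (2) for almost every $s$, and by monotonicity for all $s$.
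\end{proof}

We will use the following simple observation. Let $\theta$ be the angle of rotation about a great circle; the coordinates $a$ and $b$ are examples. Let $F$ be a set of finite perimeter, and suppose that almost every $\theta$-line which starts on $\{\theta=\theta_0\}$ in the positive direction eventually leaves $F$. Then
\begin{equation}\label{eq:cut}
\text{the perimeter of }F\cap\{\theta<\theta_0\}\text{ is at most that of }F .
\end{equation}
Indeed, the projection along the $\theta$-lines onto $\{\theta=\theta_0\}$ does not increase area, and the projection of the boundary that is removed covers the boundary that is created.

\begin{prop}\label{P:regular}
The set $\Sigma$ is an oriented, properly embedded minimal surface in $Y$. Its boundary consists of the edges, and it is of class $C^1$ up to the boundary.
\end{prop}

\begin{proof}
Near $K_V$ we use Proposition~\ref{P:existence}(1). At the other points near which $\calC_n$ imposes no constraint, we use (G3). By Lemma~\ref{L:nocontact}, two kinds of points $q\in\Sigma$ remain.

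\emph{Points on a face, or on the lateral boundary of a $\wh W_j$ outside the slab.} Near such a point, either $E$ or its complement is confined to one side of a sphere $a=\mathrm{const}$ or $b=\mathrm{const}$, or to the intersection of two such half-spaces, and it minimizes perimeter under this constraint. By \eqref{eq:cut} it minimizes perimeter near $q$ without the constraint. By (G3), $\Sigma$ is a smooth minimal surface near $q$.

A smooth surface in a right-angled wedge cannot touch the edge of the wedge, so $q$ does not lie over a corner of $W_j$. In the other cases, the strong maximum principle shows that $\Sigma$ contains a neighbourhood of $q$ in the face or wall. By connectedness it contains the whole face, or the whole part of the wall on that side of the slab. For a wall this contradicts Lemma~\ref{L:nocontact}, and for a face it contradicts Lemma~\ref{L:cusp}(1). So points of this kind do not occur.

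\emph{Points on an edge.} Let $B$ be a small ball around such a point. Let $\theta$ be the angle of rotation about the edge, normalized so that the $a$-face is $\theta=0$, the $b$-face is $\theta=\frac{3\pi}2$, and the exterior of the hole is $0<\theta<\frac{3\pi}2$. The oriented boundary of $E$ outside the open hole prism is an integral current $T$ of multiplicity one in $B$, and $\partial T$ is the edge. We claim that $T$ is area-minimizing in $B$.

Let $\wt B$ be the universal cover of the complement of the edge in $B$, on which $\theta$ is real-valued. Let $\wt E\subset\wt B$ be the union of $\{\theta\leq0\}$ and the part of $E$ in $0<\theta<\frac{3\pi}2$. Let $\varphi:\wt B\to\Z$ be the function that equals $\chi_{\wt E}$ for $0<\theta<2\pi$ and decreases by $1$ under $\theta\mapsto\theta+2\pi$. The jumps of $\varphi$ form the lift of $T$.

Every competitor $T'$ differs from $T$ by the boundary of an integer-valued function $\varphi_1$ of bounded variation with compact support in $B$. The superlevel sets of $\varphi+\varphi_1$ are the deck translates of $F:=\{\varphi+\varphi_1\geq1\}$. By the coarea formula, the perimeter of $F$ in $\wt B$ therefore equals the mass of $T'$ in $B$, and $|F\sd\wt E|=\int_B|\varphi_1|<\infty$. We apply \eqref{eq:cut} to $F$ at $\theta=\frac{3\pi}2$ and, with $\theta$ reversed, to its complement at $\theta=0$. This gives a set of no larger perimeter which contains $\{\theta<0\}$, misses $\{\theta>\frac{3\pi}2\}$, and agrees with $\wt E$ near $\partial B$. It defines a competitor for $E$ in $\calC_n$. So the mass of $T'$ is at least that of $T$, as claimed.

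Since $T$ has multiplicity one everywhere, the first alternative in (G4) holds.
\end{proof}

\section{Reflection}
\label{Se:reflection}

We now continue $\Sigma$ by Schwarz reflection, following \textsc{Lawson} \cite{La}. The point that needs care is that no branch points arise on the axes.

\begin{proof}[Proof of Theorem~\ref{T:perforate}]
The map $\Phi$ sends each edge $e$ to a fibre of $p$ over a point of $(\pi\mathbb Q)^2$. By \eqref{eq:halfturn}, the half-turns $R_e$ about these finitely many fibres generate a finite group $\Gamma$. Let $X^\circ$ be the surface obtained from $\Gamma\times\Sigma$ by identifying $(\gamma,y)$ with $(\gamma R_e,y)$ whenever $y$ lies on the edge $e$. Define
$$ f_n:X^\circ\to S^3,\qquad f_n[\gamma,y]:=\gamma\,\Phi(y). $$
Near a point of an edge, the two adjacent copies of $\Sigma$ are mapped to a $C^1$ graph that is minimal off a curve. This graph is a weak solution of the minimal surface equation, and so it is smooth. Thus $f_n$ is a minimal immersion of a surface without boundary. Each $\gamma\in\Gamma$ is complex linear or antilinear, and adjacent copies belong to elements of different type. Reversing the orientation on the antilinear copies therefore orients $X^\circ$.

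The surface $\Sigma$ is compact apart from its ends at the axes. By symmetry it suffices to consider an end $\Sigma_j^\pm(s_0)$. By Lemma~\ref{L:cusp}(1), its image converges to the point $q=(e^{ia_j^\pm},0)$, and on it the distance from $q$ lies between $t$ and $t+Ct^2$. It contains two edges, which meet at $q$ in the angle $\beta_j=\pi/l$, where $l$ is an integer. The half-turns about these two edges generate a dihedral group of order $2l$ that fixes $q$ and preserves $t$.

The corresponding $2l$ copies of the end form a surface $X'\subset X^\circ$ without boundary, whose part over a small punctured ball around $q$ is properly immersed in that punctured ball. By Lemma~\ref{L:cusp}(2), its area in $B_s(q)$ is at most
$$ 2l\cdot\tfrac12\beta_js^2+O(s^3)=\pi s^2+O(s^3). $$
Cutting off a test vector field in $B_s(q)$ causes an error $O(s)$ in the first variation. So $f_n(X')$, counted with multiplicity, is a stationary integral varifold in the full ball, and its density at $q$ is $1$. By (G2) it is a smooth disc of multiplicity one near $q$. Over the punctured disc, $f_n|X'$ is a proper local diffeomorphism with one sheet, hence a diffeomorphism. We can therefore close this end of $X^\circ$ by adding one point, and $f_n$ extends to it as a minimal immersion.

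Doing this for the finitely many ends gives a compact oriented surface. By Proposition~\ref{P:existence}(1), $\Sigma$ contains the graph of a function $v_n$ over $M$ with $v_n\to0$ in $C^\infty$. We put $\iota_n(x):=[1,(x,v_n(x))]$ and let $X_n$ be the component that contains $\iota_n(M)$. Then $f_n\circ\iota_n=\Phi(\,\cdot\,,v_n)\to f|M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $M_1\subset X$ be a compact domain whose interior contains $M$. We apply Lemma~\ref{L:connect} to $M_1$, and then Proposition~\ref{P:extension} and Theorem~\ref{T:perforate} to the resulting domain of genus $\geq2$. A diagonal argument gives minimal immersions $f_n:X_n\to S^3$ of compact, connected, oriented surfaces of genus $\geq2$, and orientation-preserving embeddings $j_n:M_1\to X_n$, with $f_n\circ j_n\to f|M_1$ in $C^\infty$.

Give $X_n$ the complex structure induced by $f_n$. Its pull-back $J_n$ under $j_n$ converges smoothly to the complex structure of $X$. A small perturbation of the complex structure on a compact domain in an open Riemann surface is induced by a small perturbation of the inclusion map; see \cite[Section~4]{Fo}. So there are holomorphic embeddings $\phi_n:(M_1^\circ,J_n)\to X$ that converge to the inclusion in $C^{1,\alpha}$. For large $n$, the holomorphic embeddings $\iota_n:=j_n\circ\phi_n^{-1}$ are defined on a fixed neighbourhood of $M$. The harmonic maps $f_n\circ\iota_n$ converge to $f$ there in $C^1$, and hence smoothly on $M$.
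\end{proof}

\part{Consequences and perspectives}

\section{Consequences for the sinh-Gordon equation}
\label{Se:consequences}

We return to the questions raised in the Introduction. The first corollary concerns the local solutions, including their behavior at umbilical points.

\begin{cor}\label{C:local}
Let $\Omega\subset\C$ be a simply connected domain, $Q$ a holomorphic function on $\Omega$, and $u$ a real solution of \eqref{eq:gauss}. On every compact subset of $\Omega$, the pair $(u,Q)$ is a smooth limit of pairs $(u_n,Q_n)$ that describe compact minimal surfaces of genus $\geq2$ in holomorphic charts. If $Q$ is a non-zero constant, one can take $Q_n=Q$. In particular this applies to every real solution of the sinh-Gordon equation on $\Omega$.
\end{cor}

\begin{proof}
By the fundamental theorem of surface theory, $(u,Q)$ belongs to a conformal minimal immersion of $\Omega$. We apply Theorem~\ref{T:main} to a large closed disc in $\Omega$. If $Q$ is a non-zero constant, we then pass to the coordinates $\int\sqrt{Q_n/Q}\,dz$, which converge to $z$.
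\end{proof}

Next let $u$ be a real solution of the sinh-Gordon equation on a strip $|\mathrm{Im}\,z|<y_0$ with $u(z+1)=u(z)$. We say that $u$ \emph{closes} if, for some constant $Q$ of modulus $\frac18$, the minimal immersion with the data $(u,Q)$ also has the period $1$. We say that a periodic solution \emph{belongs to a compact surface} if such an immersion is the restriction of a compact minimal surface to an annulus in it.

In \cite[Section~3]{Kl}, the spectral data of $u$ are defined by the monodromy $\mathsf M(\lambda)$, $\lambda\in\C^*$, of the extended frame along the period. The spectral curve has its branch points and singularities over the zeros of $(\tr\mathsf M)^2-4$. The spectral divisor consists of the points $(\lambda,\mathsf M_{11}(\lambda))$ with $\mathsf M_{21}(\lambda)=0$.

\begin{cor}\label{C:periodic}
Let $0<y_1<y_0$. The following statements are equivalent.
\begin{itemize}
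\item[(a)] The solution $u$ closes.
\item[(b)] On $|\mathrm{Im}\,z|\leq y_1$, the solution $u$ is a locally smooth limit of real solutions $u_n$ with real periods $\ell_n\to1$ that belong to compact surfaces of genus $\geq2$.
\end{itemize}
In this case the monodromies of the $u_n$ converge to $\mathsf M$ locally uniformly on $\C^*$. Hence the zeros of $(\tr\mathsf M)^2-4$ and the points of the spectral divisor are the limits, with multiplicities, of the corresponding points for $u_n$.
\end{cor}

\begin{proof}
\emph{For (b) $\Rightarrow$ (a).} After passing to a subsequence, the constants $Q_n$ and the frames at $z=0$ converge. Then the immersions converge, and their limit has the period $1$.

\emph{For (a) $\Rightarrow$ (b).} Apply Theorem~\ref{T:main} to the annulus $\{|\mathrm{Im}\,z|\leq y_2\}/\Z$, where $y_1<y_2<y_0$. We obtain Hopf differentials $Q_n(z)\,dz^2$ with $Q_n\to Q$. Put
$$ \kappa_n:=\int_0^1\sqrt{Q_n/Q}\,dz,\qquad z_n:=\frac{|\kappa_n|}{\kappa_n}\int_0^z\sqrt{Q_n/Q}\,dz . $$
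For large $n$, the function $z_n$ is a holomorphic coordinate on the strip, and $z_n\to z$. In this coordinate the period is $\ell_n:=|\kappa_n|$, and the Hopf differential is constant of modulus $\frac18$. The conformal factors $u_n$ with respect to $z_n$ have the required properties.

The extended frame solves a linear differential equation whose coefficients depend continuously on $\lambda$ and on the $1$-jet of $u$. This gives the convergence of the monodromies, and the last claim follows from Hurwitz's theorem.
\end{proof}

Thus the closing condition is the only closed condition that compact surfaces impose on real simply periodic solutions.

Finally we consider blow-ups. \textsc{Carberry}, \textsc{Klein} and \textsc{Schmidt} \cite{CKS} have studied which minimal surfaces in $\R^3$ arise by blowing up constant mean curvature tori. For compact minimal surfaces in $S^3$ of unrestricted genus, the analogous question has the following answer.

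\begin{cor}\label{C:blowup}
Let $g:X\to\R^3$ be a minimal immersion of an oriented surface and $M\subset X$ a compact domain. Then $g|M$ is a smooth limit of magnified stereographic projections of pieces of compact minimal surfaces in $S^3$.
\end{cor}

\begin{proof}
The metric $(1+\eps^2|x|^2/4)^{-2}|dx|^2$ on $\R^3$ is the round sphere of radius $1/\eps$ in stereographic coordinates. Choose a compact domain whose interior contains $M$ and on which the Jacobi operator of $g$ has trivial Dirichlet kernel. By the implicit function theorem there are immersions $g_\eps$ of this domain which are minimal for that metric, and which converge smoothly to $g$ as $\eps\to0$. Apply Theorem~\ref{T:main} to each $g_\eps$ and choose a diagonal sequence.
\end{proof}

\section{Perspectives}
\label{Se:perspectives}

Theorem~\ref{T:main} determines the closure of the set of pieces of compact minimal surfaces. It does not classify these surfaces, but it shows that a classification which is valid in all genera cannot rest on any closed condition on their pieces. Several questions remain open.

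The proof uses compactness arguments and gives no bound on the genus. It would be interesting to know how the genus that is needed for a given accuracy is related to the spectral data of the piece.

The surfaces $X_n$ are in general not embedded. We do not know whether every germ of a minimal surface is a limit of pieces of compact \emph{embedded} minimal surfaces.

One would also like to have the analogous theorem for compact surfaces of non-zero constant mean curvature in $\R^3$ or $S^3$. Our construction does not give this, because a half-turn about a geodesic in the surface reverses the mean curvature vector. A replacement for the quadrilaterals would have to be found.

\appendix

\part{Appendix}

\section{A barrier near the axes}
\label{Ap:barrier}

\begin{lem}\label{L:barrier}
Let $a'<a''$, put $\ell:=a''-a'$, and let
$$ \psi=\log\tan t-\tfrac12\log\bigl((a-a')(a''-a)\bigr)-5\,(b-b_0)^2 . $$
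In the metric \eqref{eq:metric} we have $\dv(\nabla\psi/|\nabla\psi|)<0$ wherever $a'<a<a''$, $|b-b_0|\leq\frac1{10}$, $0<\sin t\leq\frac\ell2$ and $\cos^2t>\frac45$.
\end{lem}

\begin{proof}
Write $s=\sin t$, $c=\cos t$ and $\psi=\log\tan t-\varphi(a)-g(b)$. The function $\log\tan t$ is harmonic, and so
$$ \Delta\psi=-\frac{\varphi''}{c^2}-\frac{g''}{s^2},\qquad|\nabla\psi|^2=\frac{1+s^2\varphi'^2+c^2g'^2}{c^2s^2}. $$
We insert this into the identity
$$ |\nabla\psi|^3\dv\frac{\nabla\psi}{|\nabla\psi|}=|\nabla\psi|^2\Delta\psi-\tfrac12\bigl\langle\nabla\psi,\nabla|\nabla\psi|^2\bigr\rangle . $$
After multiplication by $c^4s^4$, the right side becomes
\begin{equation}\label{eq:barrier}
-s^2\varphi''\,(1+c^2g'^2)-c^2g''\,(1+s^2\varphi'^2)+c^2-s^2-s^4\varphi'^2+c^4g'^2 .
\end{equation}
With $P:=((a-a')(a''-a))^{-1}$ we have $-\varphi''=2\varphi'^2+P$ and $\varphi'^2=P\,(\frac14\ell^2P-1)$. The second equation gives $P\leq\varphi'^2+8/\ell^2$. Since $s\leq\ell/2$, it follows that $-s^2\varphi''\leq3\,(1+s^2\varphi'^2)$. Moreover $g''=10$ and $|g'|\leq1$. So \eqref{eq:barrier} is at most
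$$ (6-10c^2)(1+s^2\varphi'^2)+2, $$
which is negative for $c^2>\frac45$.
\end{proof}

\end{document}
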